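\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\makeatletter
\@addtoreset{equation}{subsection}
\makeatother
\renewcommand{\theequation}{\thesubsection.\arabic{equation}}

\newtheorem{dfn}{Definition}[subsection]
\newtheorem{prop}[dfn]{Proposition}
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{cor}[dfn]{Corollary}

\newcommand\CC{{\mathcal{C}}}
\newcommand\MM{{\mathcal{M}}}
\newcommand\Z{{\mathbb{Z}}}
\newcommand\Q{{\mathbb{Q}}}
\newcommand\C{{\mathbb{C}}}
\newcommand\XX{{\langle\langle X\rangle\rangle}}
\newcommand\DN{{\widehat{\sf DN}}}
\newcommand\gr{{\rm gr}}

\begin{document}

\title{An arithmetic characterization of mapping classes\\ by their Johnson maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the image of the mapping class group of a compact oriented
surface with non-empty boundary in the automorphism group of the completed
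fundamental groupoid. An automorphism fixing the boundary comes from a
diffeomorphism if and only if its Magnus coefficients are integers and the
sum of their absolute values in degree $m$ has exponential growth rate less
than $40/39$. This describes the image of the geometric Johnson homomorphism
in every genus. The proof rests on a gap theorem which singles out a free
group inside its pronilpotent completion. As an application, the Milnor
invariants of a string link either are those of a pure braid or grow
exponentially, and the same alternative holds for homology cylinders.
\end{abstract}

\begin{center}
{\large Introduction}
\end{center}

Let $S$ be a compact connected oriented surface with non-empty boundary, and
$E\subset S$ a finite set meeting every boundary component. The mapping class
group $\MM(S,E)$ acts on the fundamental groupoid $\CC$ of $S$ with object set
$E$, and hence on the completion $\widehat{\Q\CC}$ of its linear span.
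Kawazumi and Kuno \cite{KK} studied the resulting homomorphism
$$
\DN\colon \MM(S,E)\to A(S,E)
$$
to the group of automorphisms of $\widehat{\Q\CC}$ preserving the coproduct.
For $E\subset\partial S$ it is injective, and its logarithm embeds the Torelli
group into the completed Goldman Lie algebra. They asked for a
characterization of the image of the Dehn-Nielsen homomorphism
(\cite{KK} \S3.1). Before completion this is a matter of classical surface
topology. After completion the target is far larger than the mapping class
group. It contains real flows along Dehn twists, the actions of all homology
cylinders, and uncountably many automorphisms with integer coefficients.

In this paper we characterize the image after completion. Once a free basis
of $\pi_1(S)$ is chosen, an element $U\in A(S,E)$ is given by finitely many
non-commutative power series, whose coefficients are the entries of the
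Johnson maps of $U$ in the sense of \cite{Ka}. Let $a_m(U)$ be the sum of the
absolute values of the coefficients in degree $m$. Theorem \ref{main} says
that an automorphism $U$ fixing the boundary is a mapping class if and only if
$$
\mbox{its coefficients are integers}\quad\mbox{and}\quad
\limsup_{m\to\infty}a_m(U)^{1/m}<\frac{40}{39}.
$$
In that case $a_m(U)$ grows polynomially. So no intermediate growth occurs,
and the constant separating the two regimes depends neither on the surface nor
on the basis. Neither of the two conditions can be dropped. As consequences we
obtain the image of the geometric Johnson homomorphism of \cite{KK}
(Corollary \ref{tau}), and a formula for the stretch factor of a
pseudo-Anosov class in terms of its Johnson maps (Corollary \ref{stretch}).

The main step concerns a free group $F$ alone. The Magnus expansions of
elements of $F$ are group-like series with integer coefficients, but so are
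those of all the elements of its pronilpotent completion \cite{CFL} \cite{Ne}.
Theorem \ref{gap} states that such a series belongs to $F$ as soon as it
converges absolutely at radius $39/40$, and that the logarithm of its norm is
then comparable to its word length. Since the series is group-like, it
transforms in a simple way when all the generators are multiplied by a scalar.
This extends its domain of convergence to certain triangular matrices whose
off-diagonal entries are \emph{larger} than $1$. The coefficients of words
with many syllables are then too small to be non-zero integers.

Our application is to dimension three. A homology cylinder over $S$ defines an
element of $A(S,E)$ with integer coefficients. We show in \S\ref{sec:4} that
these coefficients grow exponentially, unless the cylinder acts as a mapping
class. In particular, a string link whose Milnor invariants grow
subexponentially has the same Milnor invariants as a single pure braid, in all
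lengths at once.

Earlier work on the image of the Johnson homomorphisms treats one graded
quotient at a time. Morita \cite{Mo} and Enomoto and Satoh \cite{ES} found
linear obstructions, Hain \cite{Ha} proved that the rational image is generated
in degree one if the genus is at least three, and Naef and Willwacher \cite{NW}
obtained higher obstructions from graph complexes. See \cite{Ku} for a recent
survey. The present criterion is of a different kind, since it involves all
degrees together. Its last step, playing an integer coefficient against
Cauchy's estimate, is the classical one behind the theorems of Carlson
\cite{Ca} and P\'olya \cite{Po}. Recovering a path from its series by
developing it in matrix groups is an idea of Hambly and Lyons \cite{HL}, and
the role of the longest word without equal adjacent letters appears in Lyons
and Xu \cite{LX}. The recent preprint \cite{Sig} characterizes the series of
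paths of bounded variation among real group-like series. Such series have
polynomial growth in our coordinates, whereas we allow exponential growth and
use integrality instead.

We should say what is not achieved here. We describe the image itself, and
we do not obtain equations for its Zariski closure or the ranks of its graded
quotients, a harder problem which is also raised in \cite{KK}. Closed surfaces
are not covered. Finally, we do not claim that $40/39$ is optimal. For free
groups the optimal constant is at most $4$ (Proposition \ref{four}).

\tableofcontents

\section{Magnus series}
\label{sec:1}

Throughout \S\ref{sec:1} and \S\ref{sec:2}, $F$ is the free group on
$x_1,\dots,x_n$, and $|g|$ is the word length of $g\in F$. For a subring
$K\subset\C$ we write $K\XX$ for the ring of formal power series in
non-commuting variables $X_1,\dots,X_n$. The substitution $x_i\mapsto 1+X_i$
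identifies the completed group ring $\widehat{KF}$ with $K\XX$. It is injective
on $F$ \cite{Ma}, so we regard $F$ as a subset of $\Z\XX$.

\subsection{Norms and growth}

Let $f=\sum_v f_v\,v\in\C\XX$, where $v$ runs over the words in
$X_1,\dots,X_n$. We denote the length of $v$ by $|v|$. For $0<t<1$ we set
$$
a_m(f):=\sum_{|v|=m}|f_v|,\qquad
\|f\|_t:=\sum_{m\ge0}a_m(f)t^m,\qquad
\gr(f):=\limsup_{m\to\infty}a_m(f)^{1/m}.
$$
The series with $\|f\|_t<\infty$ form a Banach algebra, and $\gr(f)<1/t$
implies $\|f\|_t<\infty$. Since $a_m(x_i^{\pm1})\le1$ for all $m$, every
$g\in F$ satisfies
\begin{equation}
a_m(g)\le(m+1)^{|g|}\quad\mbox{and}\quad \|g\|_t\le(1-t)^{-|g|}.
\label{poly}
\end{equation}

We use the Hilbert space operator norm for complex matrices. If
$N=(N_1,\dots,N_n)$ is a tuple of square matrices, $N_v$ denotes the product
obtained from $v$ by replacing each $X_i$ by $N_i$. If $\|N_i\|\le t$ for all
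$i$ and $\|f\|_t<\infty$, then $f[N]:=\sum_vf_vN_v$ converges absolutely.

\subsection{Group-like series}

The coproduct of $\C\XX$ is given by
$\Delta X_i=X_i\widehat\otimes1+1\widehat\otimes X_i+X_i\widehat\otimes X_i$.
A series $g$ is \emph{group-like} if its constant term is $1$ and
$\Delta g=g\widehat\otimes g$. It is \emph{integral} if $g\in\Z\XX$. We denote
by $e(g)$ the sum of the coefficients of $X_1,\dots,X_n$ in $g$. For $g\in F$
this is the total exponent sum.

\begin{lem}\label{scale}
Let $g$ be group-like with $\|g\|_t<\infty$. Suppose $u\in\C$ and a tuple of
matrices $N$ satisfy $|u|+(1+|u|)\|N_i\|\le t$ for all $i$. Then
$$
g[\,u+(1+u)N\,]=(1+u)^{e(g)}\,g[N].
$$
Here $u+(1+u)N$ is the tuple of the matrices $uI+(1+u)N_i$, and
$(1+u)^{e(g)}$ is the sum of the binomial series. In particular, if $e(g)$ is
real, then $(1+t)^{e(g)}\le\|g\|_t$.
\end{lem}

\begin{proof}
Let $\chi\colon\C\XX\to\C[[y]]$ be the continuous homomorphism with
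$\chi(X_i)=y$, and put $p:=\chi(g)$. Applying $\chi\widehat\otimes\chi$ to
$\Delta g=g\widehat\otimes g$, we get $p(y+y'+yy')=p(y)p(y')$. The derivative
in $y'$ at $0$ is $(1+y)p'(y)=e(g)p(y)$, so $p=(1+y)^{e(g)}$. Applying
$\chi\widehat\otimes1$ instead, we find that the substitution
$X_i\mapsto y+X_i+yX_i$ sends $g$ to $(1+y)^{e(g)}g$, as a formal series in
$X_1,\dots,X_n$ and the central variable $y$.

Expand the substituted series completely, and put $y=u$ and $X_i=N_i$. By the
assumption on $u$ and $N$, the norms of all the terms add up to at most
$\|g\|_t$. So we may rearrange the terms, and the formal identity gives the
asserted one. The last statement is the case $u=t$ and $N=0$.
\end{proof}

\subsection{Series with boundedly many syllables}

A \emph{pattern} of length $k\ge1$ is a sequence
$P=(i_1,\dots,i_k)\in\{1,\dots,n\}^k$ with $i_j\neq i_{j+1}$ for all $j$. Every
non-empty word is uniquely of the form
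$X_{i_1}^{\ell_1}\cdots X_{i_k}^{\ell_k}$ with $(i_1,\dots,i_k)$ a pattern and
all $\ell_j\ge1$. The powers $X_{i_j}^{\ell_j}$ are its \emph{syllables}. We
collect the coefficients of $g\in\C\XX$ on the words of pattern $P$ in the
commutative series
$$
g^P(s_1,\dots,s_k):=\sum_{\ell_1,\dots,\ell_k\ge1}
g_{X_{i_1}^{\ell_1}\cdots X_{i_k}^{\ell_k}}\;
s_1^{\ell_1-1}\cdots s_k^{\ell_k-1}.
$$

\begin{prop}\label{bounded}
Let $g$ be group-like. Suppose that $g^P\ne0$ for a pattern
$P=(i_1,\dots,i_k)$, and that $g^{P'}=0$ for every longer pattern $P'$. Then
there are non-zero complex numbers $b_1,\dots,b_k$ such that
\begin{equation}
g=(1+X_{i_1})^{b_1}\cdots(1+X_{i_k})^{b_k}
\quad\mbox{and}\quad
g^P=\prod_{j=1}^k\frac{(1+s_j)^{b_j}-1}{s_j}.
\label{product}
\end{equation}
If $g$ is integral, then all the $b_j$ are integers, and so $g\in F$.
\end{prop}

\begin{proof}
The elements $T_i:=\log(1+X_i)$ are primitive. Write $g=\sum_vc(v)\,v$ as a
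series in words in $T_1,\dots,T_n$. The change of variables between $X_i$ and
$T_i$ preserves the space of series supported on the words of any given
pattern. Hence $c$ vanishes on words with more than $k$ syllables, but not on
all the words of pattern $P$. Since $g$ is group-like, $c(v')c(v)$ is the sum
of the values of $c$ on all the shuffles of $v'$ and $v$.

For $\nu\in\Z_{\ge0}^k$ we write
$T^\nu:=T_{i_1}^{\nu_1}\cdots T_{i_k}^{\nu_k}$ and $\nu!:=\prod_j\nu_j!$.
Take $v'=T^\ell$ with $\ell\in\Z_{>0}^k$. A shuffle of $T^\ell$ and $v$ with at
most $k$ syllables has pattern $P$, and its $j$-th syllable contains the $j$-th
syllable of $T^\ell$. So it equals $T^{\ell+\nu}$ for some $\nu$ with
$T^\nu=v$, and each such $\nu$ arises from exactly
$\prod_j\binom{\ell_j+\nu_j}{\nu_j}$ shuffles. In terms of the non-zero
function $d(\ell):=\ell!\,c(T^\ell)$ on $\Z_{>0}^k$, we obtain
\begin{equation}
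c(v)\,d(\ell)=\sum_{\nu:\,T^\nu=v}\frac{d(\ell+\nu)}{\nu!}.
\label{shift}
\end{equation}

Let the polynomial ring $\C[y_1,\dots,y_k]$ act on the functions on
$\Z_{>0}^k$, the variable $y_j$ acting by the shift $\ell_j\mapsto\ell_j+1$.
The coefficient of $v$ in $\exp(y_1T_{i_1})\cdots\exp(y_kT_{i_k})$ is the
polynomial $R_v:=\sum_{T^\nu=v}y^\nu/\nu!$. The equation (\ref{shift}) says
that $R_v-c(v)$ annihilates $d$. Since $d\ne0$, these polynomials generate a
proper ideal, and by the Nullstellensatz they have a common zero
$(b_1,\dots,b_k)$. This is the first formula in (\ref{product}). A word of
pattern $P$ in this product must take at least one letter from each factor,
which gives the second formula. As $g^P\ne0$, no $b_j$ vanishes.

Now assume $g$ is integral. Then $B:=\prod_jb_j=g^P(0)$ is a non-zero integer,
and so is $(B/b_j)\binom{b_j}{m}$ unless it vanishes, being the coefficient of
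$s_j^{m-1}$ in $g^P$. The case $m=2$ shows $b_j\in\Q$. If a prime $p$ divided
the denominator of $b_j$, the $p$-adic valuation of $\binom{b_j}{m}$ would be
at most $-m$ for every $m\geq1$, which is impossible. Hence $b_j\in\Z$.
\end{proof}

\section{The gap theorem}
\label{sec:2}

For the rest of the paper we fix
$$
r:=\frac{39}{40},\qquad w:=\frac{61}{60},\qquad
\Omega:=\Bigl\{s\in\C;\ |s-2|<\frac{18}{7}\Bigr\}.
$$
The disk $\Omega$ contains $-\frac12$, $0$ and $1$, but not $-1$. The M\"obius
transformation
\begin{equation}
h(\zeta):=\frac{64}{63}\cdot\frac{\zeta}{1-\frac79\zeta}
\label{moebius}
\end{equation}
has real coefficients and sends $-1,0,1$ to $-\frac47,0,\frac{32}7$. So it maps
the unit disk onto $\Omega$. The two inequalities which drive the proof are
$w>1$ and $h'(0)>1$.

\subsection{Analytic continuation}

\begin{lem}\label{block}
For any $s\in\Omega$ the matrix
$$
B(s):=\begin{pmatrix}-2/3& w/3\\ 0&(s-2)/3\end{pmatrix}
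$$
has norm at most $r$.
\end{lem}

\begin{proof}
Put $z:=(s-2)/3$, so that $|z|<6/7$. The Hermitian matrix $r^2I-B(s)^*B(s)$ has
the positive upper left entry $r^2-\frac49$, and its determinant is
$$
\Bigl(r^2-\frac49\Bigr)\bigl(r^2-|z|^2\bigr)-\frac{r^2w^2}{9}.
$$
We have $r^2-\frac49>0.506$ and $r^2-\frac{36}{49}>0.2159$. The product of
these two bounds exceeds $0.1092$, while $r^2w^2/9<0.1092$. Hence the matrix is
positive definite.
\end{proof}

\begin{prop}\label{continuation}
Let $g$ be integral and group-like with $\|g\|_r<\infty$, and let $P$ be a
pattern of length $k$. Then $g^P$ extends to a holomorphic function on
$\Omega^k$, and
$$
|g^P(s)|\le w^{-k}\,\|g\|_r^{\,3}\qquad\mbox{for all }s\in\Omega^k.
$$
\end{prop}

\begin{proof}
Let $P=(i_1,\dots,i_k)$, and let $E_{j,j'}$, $0\le j,j'\le k$, be the matrix
units. For $s\in\C^k$ and $b>0$ we define
$$
N_i(s,b):=\sum_{j:\,i_j=i}\bigl(b\,E_{j-1,j}+s_jE_{j,j}\bigr),\qquad
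Y_i(s,b):=-\frac23I+\frac13N_i(s,b).
$$
One passes from the index $j-1$ to $j$ only by the letter $X_{i_j}$, one stays
at $j\ge1$ only by the same letter, and one cannot stay at $0$. Hence the
$(0,k)$-entry of $N_v$ is $b^k\prod_js_j^{\ell_j-1}$ if
$v=X_{i_1}^{\ell_1}\cdots X_{i_k}^{\ell_k}$ with all $\ell_j\ge1$, and is $0$
for every other word. For small $s$ and $b$ this gives
\begin{equation}
g[N(s,b)]_{0,k}=b^k\,g^P(s).
\label{corner}
\end{equation}
Expanding $Y_v$, we also see that $(Y_v)_{0,k}=b^kQ_v(s)$ for a polynomial
$Q_v$ which does not depend on $b$.

Since $i_j\ne i_{j+1}$, the pairs $\{j-1,j\}$ with $i_j=i$ are pairwise
disjoint. So $Y_i(s,w)$ is block diagonal, its blocks being the matrices
$B(s_j)$ with $i_j=i$ and some $1\times1$ blocks $-\frac23$. If
$s\in\Omega^k$, then Lemma \ref{block} gives $\|Y_i(s,w)\|\le r$, and
therefore $|Q_v(s)|\le w^{-k}r^{|v|}$. It follows that
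$$
H(s):=\sum_vg_vQ_v(s)
$$
converges uniformly on $\Omega^k$ to a holomorphic function with
$|H|\le w^{-k}\|g\|_r$.

Now take $s$ and $b$ so small that $\frac23+\frac53\|N_i(s,b)\|\le r$ for all
$i$. Lemma \ref{scale} with $u=-\frac23$ gives
$g[Y(s,b)]=3^{-e(g)}g[N(s,b)]$. Comparing the $(0,k)$-entries and using
(\ref{corner}), we obtain $g^P(s)=3^{e(g)}H(s)$ near $s=0$. This is the
required extension.

It remains to check $3^{e(g)}\le\|g\|_r^2$. If $e(g)\le0$, this holds because
$\|g\|_r\ge1$. If $e(g)>0$, it follows from $3<(1+r)^2$ and the last statement
of Lemma \ref{scale}.
\end{proof}

\subsection{The free group in its completion}

\begin{thm}\label{gap}
Let $g\in\Z\XX$ be group-like with $\|g\|_r<\infty$. Then $g\in F$, and
$$
w^{|g|/3}\le\|g\|_r\le40^{|g|}.
$$
In particular, an integral group-like series either lies in $F$ and has
polynomial growth, or satisfies $\gr(g)\ge40/39$.
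\end{thm}

\begin{proof}
We may assume $g\ne1$. Let $P$ be a pattern of length $k$ with $g^P\ne0$, and
let $c\,s^\nu$ be a non-zero term of $g^P$ of least total degree $|\nu|$. Then
$c$ is a non-zero integer. By Proposition \ref{continuation}, the function
$g^P(h(\zeta_1),\dots,h(\zeta_k))$ is holomorphic on the unit polydisk and
bounded by $w^{-k}\|g\|_r^3$. By (\ref{moebius}) and the minimality of $|\nu|$,
its coefficient of $\zeta^\nu$ is $c\,(64/63)^{|\nu|}$. Cauchy's estimate gives
$$
1\le|c|\,(64/63)^{|\nu|}\le w^{-k}\|g\|_r^3.
$$
Hence the lengths of the patterns $P$ with $g^P\ne0$ are bounded. Choose one of
maximal length $k$. By Proposition \ref{bounded} we have
$g=x_{i_1}^{b_1}\cdots x_{i_k}^{b_k}\in F$ with non-zero integers $b_j$, and
$|g|=\sum_j|b_j|$.

Since $-1\notin\Omega$, the formula (\ref{product}) for $g^P$ is valid on the
whole of $\Omega^k$. Evaluate it at $s_j=1$ if $b_j>0$, and at $s_j=-\frac12$
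if $b_j<0$. The $j$-th factor has absolute value at least
$2^{|b_j|}-1\ge w^{|b_j|-1}$. Therefore $w^{|g|-k}\le w^{-k}\|g\|_r^3$, which
is the lower bound for $\|g\|_r$. The upper bound and the polynomial growth
are (\ref{poly}).
\end{proof}

The theorem fails at small radii.

\begin{prop}\label{four}
If $n\ge2$, there is an integral group-like series $g\notin F$ with
$\|g\|_{1/4}<\infty$, and hence with $\gr(g)\le4$.
\end{prop}

\begin{proof}
Define $g_0:=x_1$, $g_1:=x_2$ and
$g_{k+2}:=g_kg_{k+1}g_k^{-1}g_{k+1}^{-1}$. Two non-commuting elements of $F$
form a free basis of the subgroup they generate. So, by induction, $g_k$ and
$g_{k+1}$ do not commute, and $g_k\ne1$. The lowest degree of $g_k-1$ tends to
infinity. Put $\epsilon_k:=\|g_k-1\|_{1/4}$. From
$g_{k+2}-1=(g_kg_{k+1}-g_{k+1}g_k)g_k^{-1}g_{k+1}^{-1}$ we obtain inductively
$\epsilon_k\le\frac14$ and
$$
\epsilon_{k+2}\le\frac{2\epsilon_k\epsilon_{k+1}}{(1-\epsilon_k)(1-\epsilon_{k+1})}
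\le\frac89\,\epsilon_{k+1}.
$$
Thus $\sum_k\epsilon_k<\infty$. Choose an infinite set $J$ of indices along
which the lowest degree of $g_k-1$ strictly increases. The ordered products
$\prod_{k\in J'}g_k$, $J'\subset J$, are pairwise distinct integral group-like
series of finite norm. There are uncountably many of them, while $F$ is
countable.
\end{proof}

\section{Oriented surfaces}
\label{sec:3}

Let $S$ be a compact connected oriented surface with non-empty boundary which
is not a disk, and $E\subset S$ a finite set meeting every component of
$\partial S$. We denote by $\MM(S,E)$ the group of diffeomorphisms of $S$
fixing $E\cup\partial S$ pointwise, modulo isotopies fixing the same set.

\subsection{Johnson coefficients}

For $p,q\in E$ let $\CC(p,q)$ be the set of homotopy classes of paths from $p$
to $q$. Paths are composed from left to right. Choose $*\in E\cap\partial S$,
a free basis $x_1,\dots,x_n$ of $\pi:=\CC(*,*)$, and paths
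$\gamma_p\in\CC(*,p)$, $p\in E$, with $\gamma_*$ constant. The map
$\gamma\mapsto\gamma_p\gamma\gamma_q^{-1}$ identifies $\CC(p,q)$ with $\pi$,
and the completion $\widehat{\Q\CC}(p,q)$ of \cite{KK} \S2.1 with
$\widehat{\Q\pi}=\Q\XX$. In particular $\CC$ embeds into $\widehat{\Q\CC}$.

The group $A(S,E)$ of \cite{KK} Definition 3.3.1 consists of the bicontinuous
$\Q$-linear automorphisms of $\widehat{\Q\CC}$ which fix the objects and
preserve the augmentation and the coproduct. Let $A_\partial(S,E)$ be the
subgroup fixing every path in $\partial S$ with endpoints in $E$. The action
of diffeomorphisms on paths gives the homomorphism
$$
\DN\colon\MM(S,E)\to A_\partial(S,E).
$$

\begin{dfn}
The \emph{Johnson series} of $U\in A(S,E)$ are the elements
$$
U(x_i),\quad 1\le i\le n,\qquad\mbox{and}\qquad U(\gamma_p)\gamma_p^{-1},\quad p\in E,
$$
of $\Q\XX$. We call $U$ \emph{integral} if all of them lie in $\Z\XX$. We denote
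by $a_m(U)$ the sum of the numbers $a_m(f)$, and by $\|U\|_r$ the maximum of
the norms $\|f\|_r$, where $f$ runs over the Johnson series. We put
$\gr(U):=\limsup_m a_m(U)^{1/m}$.
\end{dfn}

The Johnson series are group-like, and they determine $U$. If $E=\{*\}$, they
record the total Johnson map of \cite{Ka} for the standard Magnus expansion.
Integrality means that $U$ sends every path into the integral completion, so it
does not depend on our choices. The number $\gr(U)$ may depend on them.

\subsection{The image of the Dehn-Nielsen homomorphism}

We need the following form of Nielsen's theorem, which is a special case of
\cite{Wa} Lemma 1.4.3. \emph{If $f\colon S\to S$ is the identity on
$\partial S$ and is injective on the fundamental group, then $f$ is homotopic
relative to $\partial S$ to a covering map.} The exceptional case in that
lemma, an annulus deformed into the boundary, cannot occur here, because $f$
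fixes both boundary circles.

\begin{thm}\label{main}
For $U\in A_\partial(S,E)$ the following conditions are equivalent.
\begin{enumerate}
\item[{\rm (i)}] $U=\DN(\varphi)$ for some $\varphi\in\MM(S,E)$.
\item[{\rm (ii)}] $U$ is integral, and $a_m(U)$ is bounded by a polynomial in $m$.
\item[{\rm (iii)}] $U$ is integral, and $\gr(U)<40/39$.
\end{enumerate}
Moreover, let $L(\varphi)$ be the maximal word length of the elements
$\varphi(x_i)$ and $\varphi(\gamma_p)\gamma_p^{-1}$ of $\pi$. Then
\begin{equation}
w^{L(\varphi)/3}\le\|\DN(\varphi)\|_r\le40^{L(\varphi)}.
\label{height}
\end{equation}
\end{thm}

\begin{proof}
The implication (i) $\Rightarrow$ (ii) follows from (\ref{poly}), and (ii)
$\Rightarrow$ (iii) is clear. The estimate (\ref{height}) follows from
Theorem \ref{gap}.

Assume (iii). By Theorem \ref{gap} all the Johnson series of $U$ lie in $\pi$.
Since the $x_i$ and the $\gamma_p$ generate the groupoid $\CC$, the
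automorphism $U$ restricts to an injective functor $\CC\to\CC$.

Put $E_0:=E\cap\partial S$, and let $\CC_0\subset\CC$ be the full subgroupoid
on $E_0$. Choose a cell decomposition of $S$ with vertex set $E_0$ in which
$\partial S$ is a subcomplex. Define $f$ to be the identity on $\partial S$,
and to send each of the other edges $\gamma$ to a path representing
$U(\gamma)$. Since $U$ is a functor fixing the boundary edges, the attaching
loop of every $2$-cell is sent to a null-homotopic loop. So $f$ extends to a
map $S\to S$ inducing $U$ on $\CC_0$. By Nielsen's theorem it is homotopic
relative to $\partial S$ to a covering map. This covering is the identity on
the boundary, so it has one sheet. Hence there is a diffeomorphism $\varphi_0$
which fixes $\partial S$ pointwise and induces $U$ on $\CC_0$. After an isotopy
relative to $\partial S$, we may assume that $\varphi_0$ fixes $E$.

For $p\in E\setminus E_0$ put
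$\delta_p:=\varphi_0(\gamma_p)^{-1}U(\gamma_p)\in\CC(p,p)$. Moving these points
one at a time, we find an isotopy $\psi_t$ relative to $\partial S$ such that
$\psi_0={\rm id}$, $\psi_1$ fixes $E$, and the loop $t\mapsto\psi_t(p)$
represents $\delta_p$ for each such $p$. Then $\psi_1$ acts trivially on
$\CC_0$, and sends any $\gamma\in\CC(*,p)$ to $\gamma\delta_p$. Thus
$\varphi:=\psi_1\varphi_0$ agrees with $U$ on all the $x_i$ and $\gamma_p$. By
continuity $\DN(\varphi)=U$. This proves (i).
\end{proof}

Integrality cannot be omitted from (ii) or (iii). For example, let $S$ be the
torus with one boundary component and $E=\{*\}$, with boundary loop
$x_1x_2x_1^{-1}x_2^{-1}$. The fractional Dehn twist $x_1\mapsto x_1$,
$x_2\mapsto x_2(1+X_1)^{1/2}$ belongs to $A_\partial(S,E)$ and has bounded
$a_m$, but it is not a mapping class. We shall see in \S\ref{sec:4-1} that the
growth condition cannot be weakened to $\gr(U)<\infty$.

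\subsection{The geometric Johnson homomorphism and the stretch factor}

Suppose $E$ consists of one point on each boundary component. We recall the
following from \cite{KK} \S6. The completed Goldman Lie algebra acts on
$\widehat{\Q\CC}$ by derivations through a homomorphism $\sigma$. Its elements
of filtration degree at least $3$ whose derivations preserve the coproduct form
a Lie algebra $L^+(S,E)$, and $\exp\circ\,\sigma\colon L^+(S,E)\to A(S,E)$ is
injective (\cite{KK} Theorem 6.2.1 and Lemma 6.3.1). The Torelli group
$\mathcal{I}(S,E)$ is the kernel of the action of $\MM(S,E)$ on the quotient
$\Q\CC/F_2\Q\CC$ by the second term of the augmentation filtration. The
geometric Johnson homomorphism $\tau\colon\mathcal{I}(S,E)\to L^+(S,E)$ is
defined by $\exp\sigma(\tau(\varphi))=\DN(\varphi)$.

\begin{cor}\label{tau}
An element $u\in L^+(S,E)$ lies in the image of $\tau$ if and only if
$\exp\sigma(u)$ is integral and $\gr(\exp\sigma(u))<40/39$.
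\end{cor}

\begin{proof}
Necessity is Theorem \ref{main}. For the converse, note that every free loop
can be pushed off $\partial S$. So $\sigma(u)$ annihilates the boundary paths,
and $\exp\sigma(u)\in A_\partial(S,E)$. By Theorem \ref{main} we have
$\exp\sigma(u)=\DN(\varphi)$ for some $\varphi$. Since $u$ has filtration
degree at least $3$, the derivation $\sigma(u)$ takes values in $F_2$ (see the
proof of \cite{KK} Theorem 4.1.1). Hence $\varphi\in\mathcal{I}(S,E)$, and
$u=\tau(\varphi)$ by the injectivity of $\exp\circ\,\sigma$.
\end{proof}

\begin{cor}\label{stretch}
Suppose $\partial S$ is connected and $E=\{*\}$. If $\varphi\in\MM(S,E)$ is
pseudo-Anosov with stretch factor $\lambda$, then
$$
\log\lambda=\lim_{m\to\infty}\frac1m\log\log\|\DN(\varphi^m)\|_r.
$$
\end{cor}

\begin{proof}
By (\ref{height}), $\log\|\DN(\varphi^m)\|_r$ is bounded above and below by
positive constant multiples of $L(\varphi^m)$. By Thurston's theorem, the
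exponential growth rate of $L(\varphi^m)$ is $\lambda$ (\cite{FLP}
Expos\'e 10).
\end{proof}

\section{Homology cylinders and string links}
\label{sec:4}

\subsection{Homology cylinders}
\label{sec:4-1}

In this subsection we suppose $E\subset\partial S$. A \emph{homology cylinder}
over $S$ is a compact oriented $3$-manifold $M$ with two embeddings
$i_\pm\colon S\to\partial M$ which induce isomorphisms on integral homology.
We require that they agree on $\partial S$, and that their images cover
$\partial M$ and meet only along $i_\pm(\partial S)$.

Put $G:=\pi_1(M,*)$. By Stallings' theorem \cite{St}, the maps $i_\pm$ induce
isomorphisms on all the lower central quotients of the fundamental groups, and
hence on the completed integral group rings. So they induce isomorphisms of
the completed groupoids, and
$$
U_M:=(i_+)_*^{-1}\circ(i_-)_*
$$
is an integral element of $A_\partial(S,E)$. We use $i_+$ to identify
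$\widehat{\Z G}$ with $\Z\XX$. Then the Johnson series of $U_M$ are the images
of the elements $i_-(x_i)$ and $i_-(\gamma_p)i_+(\gamma_p)^{-1}$ of $G$.

\begin{lem}\label{finite}
The image $f\in\Z\XX$ of any element of $G$ satisfies $\gr(f)<\infty$.
\end{lem}

\begin{proof}
Since $i_+$ is onto on $H_1$, the group $G$ is generated by the $x_i$ together
with finitely many elements $z_j\in[G,G]$. Hence $z_j=W_j(x,z)$ for some $W_j$
in the commutator subgroup of the free group on these generators. Let
$\Phi_j(X,Z)$ be the Magnus expansion of $W_j-1$, where $z_j\mapsto1+Z_j$. It
has no terms of degree less than $2$, and by (\ref{poly}) the numbers
$a_m(\Phi_j)$ grow polynomially.

The system $Z_j=\Phi_j(X,Z)$ has a unique solution in series in $X$ without
constant term, because the degree $m$ part of the right hand side involves
only the parts of $Z$ of degree less than $m$. The images of the $z_j-1$ form
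this solution. Now consider the complete metric space of tuples $Z$ of series
without constant term such that $\|Z_j\|_t\le t$ for all $j$. On this space
$\|\Phi_j\|_t\le\sum_{m\ge2}a_m(\Phi_j)t^m$, and $\Phi_j$ is Lipschitz with
constant $\sum_{m\ge2}m\,a_m(\Phi_j)t^{m-1}$. For small $t$, the map $\Phi$ is
therefore a contraction of this space into itself. So the solution satisfies
$\|Z_j\|_t\le t<1$. Thus the generators of $G$ and their inverses have finite
norm, which proves the lemma.
\end{proof}

Combining this with Theorem \ref{main}, we obtain the following.

\begin{thm}\label{cylinder}
For any homology cylinder $M$ over $S$, exactly one of the following holds.
\begin{enumerate}
\item[{\rm (i)}] $U_M=\DN(\varphi)$ for some $\varphi\in\MM(S,E)$, and
$a_m(U_M)$ is bounded by a polynomial in $m$.
\item[{\rm (ii)}] $40/39\le\gr(U_M)<\infty$.
\end{enumerate}
\end{thm}

The second case does occur. If $S$ has one boundary component, the Johnson
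homomorphisms of homology cylinders are surjective by Garoufalidis and Levine
\cite{GL}. If the genus is at least $3$, those of the mapping class group are
not, because of Morita's trace \cite{Mo}.

\subsection{Milnor invariants}

Let $\Lambda$ be an $n$-component string link in $D^2\times[0,1]$. Its exterior
is a homology cylinder over the disk with $n$ holes, whose fundamental group
$F$ is freely generated by the standard meridians $x_1,\dots,x_n$. The
longitudes of $\Lambda$ define integral group-like series
$l_1,\dots,l_n\in\Z\XX$, normalized so that the coefficient of $X_j$ in $l_j$
is $0$. The automorphism $x_j\mapsto l_j^{-1}x_jl_j$ of $\Z\XX$ fixes
$x_1\cdots x_n$, and the Milnor invariant $\mu_\Lambda(i_1\cdots i_m\,j)$ is
the coefficient of $X_{i_1}\cdots X_{i_m}$ in $l_j$. See \cite{HaL}.

\begin{thm}\label{milnor}
For any string link $\Lambda$, exactly one of the following holds. Here $I$
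runs over all the multi-indices, repetitions being allowed.
\begin{enumerate}
\item[{\rm (i)}] There is a pure braid $\beta$ with
$\mu_\Lambda(I)=\mu_\beta(I)$ for every $I$, and
$\sum_{|I|=m}|\mu_\Lambda(I)|$ is bounded by a polynomial in $m$.
\item[{\rm (ii)}] We have
$$
\frac{40}{39}\le\limsup_{m\to\infty}
\Bigl(\sum_{|I|=m}|\mu_\Lambda(I)|\Bigr)^{1/m}<\infty.
$$
\end{enumerate}
\end{thm}

\begin{proof}
The upper limit in (ii) equals $\max_j\gr(l_j)$, which is finite by
Lemma \ref{finite}. Suppose it is less than $40/39$. By Theorem \ref{gap} all
the $l_j$ lie in $F$, and their coefficients grow polynomially. So
$x_j\mapsto l_j^{-1}x_jl_j$ is an endomorphism of $F$ which sends each
generator to a conjugate of itself and fixes $x_1\cdots x_n$. By Artin's
theorem (\cite{Bi} Theorem 1.9), it is induced by a pure braid $\beta$. The
$j$-th longitudes of $\Lambda$ and $\beta$ differ by an element of $F$
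commuting with $x_j$, that is, by a power of $x_j$. By the normalization they
are equal. This proves (i).
\end{proof}

\end{document}
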